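\documentclass{amsart}
\usepackage{amsmath,amssymb,bm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ba}{{\bm{\alpha}}}
\newcommand{\bn}{{\mathbf{n}}}
\newcommand{\mm}{{\mathbf{m}}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\ff}{\mathsf{f}}
\newcommand{\fg}{\mathsf{g}}
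\newcommand{\bb}{\mathsf{b}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}

\begin{document}
\title[Local Gromov--Witten invariants of arbitrary surfaces]
{Local Gromov--Witten invariants of arbitrary surfaces via nested Hilbert schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a formula, at all genera, for the local Gromov--Witten invariants of any line bundle on any smooth projective surface. In each curve class it is a finite sum of trigonometric expressions weighted by Seiberg--Witten invariants. No toric degeneration and no positivity is assumed.
\end{abstract}
\maketitle

\section{Introduction}
Let $S$ be a smooth complex projective surface with canonical bundle $K$, and let $L$ be a line bundle on $S$. The local Gromov--Witten (GW) invariants of $(S,L)$ count curves in the total space of $L$. The Calabi--Yau case $L=K$ has received most attention. For toric del Pezzo surfaces the generating function is given at all genera by the topological vertex \cite{Zhou}. Konishi and Minabe \cite{KM} extended this formula to the del Pezzo surfaces of degree $3$, $4$ and $5$ by deforming them to toric surfaces with $-K$ nef. In degrees $1$ and $2$ there is no such deformation. Formulas for these two surfaces and for the rational elliptic surface were proposed in physics \cite{DF,KKLPV}, and their local invariants were expressed through relative invariants in \cite{BFGW}. For surfaces with a smooth canonical curve, Kool and Thomas \cite{KT} evaluated the contribution of the ``vertical'' component of the moduli space of stable pairs.

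Our aim is a single formula with no hypothesis on $S$ or on $L$, and with any number of point conditions. It is stated in Theorem \ref{thm:formula}. The coefficient of a class $\beta$ is a finite sum over the decompositions
\[
\beta=\alpha_1+2\alpha_2+3\alpha_3+\cdots
\]
into effective classes. Each term is an explicit trigonometric product times an integral over the Hilbert schemes of divisors in the classes $\alpha_k$. For $L=K$ the theorem contains the generating function considered in \cite{KM}. It applies equally to surfaces such as those of general type with $p_g=0$, which have neither a torus action, nor an anticanonical curve, nor a holomorphic two-form. For $L=\cO_S$ it gives the ordinary GW invariants of $S$ with point conditions and one Hodge class.

The argument has four steps. When $L-K$ is nef, Pardon's theorem \cite{Pardon} converts GW invariants into stable pair invariants (Proposition \ref{prop:GWPT}). We write these as integrals over products of Hilbert schemes (Proposition \ref{prop:nested}). We then carry out the integration over the Hilbert schemes of points, for all surfaces at once (Proposition \ref{prop:universal}). This is the main step. The answer consists of two sequences of universal polynomials $\ff_j,\fg_j$, read off from the poles and residues of the resolvent of an explicit matrix. Finally, the resulting formula turns out to be polynomial in $L$ at each genus, and this removes the nef condition. Each $\ff_j$ and $\fg_j$ is found by finite linear algebra, and only finitely many are needed for a given class. We do not obtain closed expressions for the infinite sums $\sum\ff_j$ and $\sum\fg_j$.

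Several ideas are borrowed. The second step rests on the formula of Gholampour and Thomas \cite{GT} for virtual classes of nested Hilbert schemes, whose relevance to local surfaces they pointed out. Laarakker \cite{La} combined it with the universality theorem of \cite{EGL} in Vafa--Witten theory. The determination of universal series on the affine plane follows \cite{GNY}. The matrix is that of Okounkov and Pandharipande \cite{OP1,OP2,OP3}; for the role of its spectrum in the theory of local curves see also \cite{Sch}. The factor $A_k$ in our formula is the product found in \cite{KT}.

Section \ref{sec:GW} contains the definitions and the passage to stable pairs. Section \ref{sec:nested} treats nested Hilbert schemes, and Section \ref{sec:universal} the universal polynomials. The formula is proved in Section \ref{sec:formula} and illustrated in Section \ref{sec:examples}. Two lemmas on the polynomials are proved in Appendices \ref{app:low} and \ref{app:rational}.

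\section{Local GW invariants and stable pairs}\label{sec:GW}
Cohomology is taken with rational coefficients. A line bundle or a divisor is denoted by the same letter as its class in $H^2$.

\begin{definition}
For $g,\ell\geq 0$ and $0\neq\beta\in H_2(S,\mathbb{Z})$, let $\varpi$ and $f$ be the universal curve and the universal map over $\bar M_{g,\ell}(S,\beta)$. Put
\[
N_{g,\beta,\ell}(L)=\int_{[\bar M_{g,\ell}(S,\beta)]^{vir}}
c(-R\varpi_*f^*L)\prod_{i=1}^{\ell}ev_i^*[pt],
\]
where $c$ is the total Chern class, and
\[
F_{S,L}=\sum_{g,\beta,\ell}N_{g,\beta,\ell}(L)\,\lambda^{2g-2}Q^\beta\frac{x^\ell}{\ell!},
\qquad
\exp(F_{S,L})=\sum_{\beta,\ell}Z^{GW}_{\beta,\ell}\,Q^\beta\frac{x^\ell}{\ell!}.
\]
\end{definition}

If $-K$ is nef and $K.\beta<0$, then $N_{g,\beta,0}(K)$ is the invariant of \cite[Definition 2.1]{KM}.

Let $p:X\to S$ be the total space of $L$. The group $\C^*$ scales the fibers with character $\ft$. We put $u=c_1(\ft)$ and $\sL=L\otimes\ft$. Then $Z^{GW}_{\beta,\ell}$ is the series of disconnected GW invariants of $X$ with $\ell$ insertions of $p^*[pt]$, defined by the localization formula \cite{GP} and evaluated at $u=1$.

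Let $P_n(X,\beta)$ be the moduli space of stable pairs $\cO_X\to G$ with compact support of class $\beta$ and $\chi(G)=n$ \cite{PT1}. Let $\theta$ be the push-forward of $\ch_2(G)\,p^*[pt]$ along $X$, for the universal $G$. Define
\[
Z^{PT}_{\beta,\ell}=\sum_n(-q)^n\int_{[P_n(X,\beta)^{\C^*}]^{vir}}
\frac{\theta^\ell}{e(N^{vir})}\bigg|_{u=1}.
\]

\begin{proposition}\label{prop:GWPT}
If $L-K$ is nef, then $Z^{PT}_{\beta,\ell}$ is a rational function of $q$, and with $q^{1/2}=e^{\sqrt{-1}\lambda/2}$,
\begin{equation}\label{eq:GWPT}
Z^{PT}_{\beta,\ell}=\big(-\sqrt{-1}\,\lambda\,q^{1/2}\big)^{(L-K).\beta}\,Z^{GW}_{\beta,\ell}.
\end{equation}
\end{proposition}

\begin{proof}
Consider a smooth family of threefolds, not necessarily proper, such that $c_1$ is nonnegative on every compact curve in a fiber. Take a compactly supported cohomology class on the space of compact $1$-cycles in the fibers. By \cite[Theorem 1.7]{Pardon}, its stable pair series is rational and is related to its GW series by \eqref{eq:GWPT}, the exponent being the Chern number of the cycles. We reduce to this statement. (The case $S\times\C$ with $K=0$ is used in \cite{ObP}.)

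Let $\mathcal Z$ be the space of compact $1$-cycles of class $\beta$ in $X$. The locus $\mathcal Z_0$ fixed by $S^1\subset\C^*$ consists of the cycles in $S$, so it is compact. On its complement $S^1$ has finite stabilizers, so the compactly supported equivariant cohomology of the complement vanishes in large degrees. Hence for $a\gg0$ the class $u^a$ on $\mathcal Z_0$ lifts to some $\xi\in H^{2a}_{c,S^1}(\mathcal Z)$.

Put $b=a+\ell-(L-K).\beta$ and consider the family
\[
X\times_{\C^*}(\C^{b+1}\setminus 0)\to\PP^b .
\]
Since $c_1(X)=p^*(L-K)$, Pardon's theorem applies to the class induced by $\xi$, multiplied by the $\ell$ insertions. By virtual localization, the corresponding equivariant integrals for $X$ are $u^bZ^{GW}_{\beta,\ell}$ and $u^bZ^{PT}_{\beta,\ell}$. The invariants of the family are their integrals over $\PP^b$, which are $Z^{GW}_{\beta,\ell}$ and $Z^{PT}_{\beta,\ell}$.
\end{proof}

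\section{Nested Hilbert schemes}\label{sec:nested}
From now on $L$ is arbitrary. For $\alpha\in H_2(S,\mathbb Z)$ let $S_\alpha$ be the Hilbert scheme of effective divisors of class $\alpha$, with universal divisor $\cD$. In particular $S_0$ is a point. It has a virtual class of dimension
\[
d(\alpha)=\tfrac12\,\alpha.(\alpha-K).
\]
The integrals over $[S_\alpha]^{vir}$ of products of K\"unneth components of $\cD$ are the Seiberg--Witten invariants of $S$ \cite{DKO,CK}.

Fix $r\geq1$. For classes $\ba=(\alpha_1,\dots,\alpha_r)$ and nonnegative integers $\bn=(n_1,\dots,n_r)$ put
\[
S_\ba=\prod_k S_{\alpha_k},\qquad [S_\ba]^{vir}=\prod_k[S_{\alpha_k}]^{vir},\qquad H_\bn=\prod_i S^{[n_i]} .
\]
Let $\cD_k$ and $\cI_i$ be the universal divisors and ideal sheaves on $S\times H_\bn\times S_\ba$. Set
\[
\cE_i=\cI_i(\cD_i+\dots+\cD_r),\qquad \cE_{r+1}=\cO,\qquad n_{r+1}=0 .
\]
We write $\pi$ for any projection along $S$, and a bar for the dual in $K$-theory.

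The nested Hilbert scheme $S^{[\bn]}_\ba\subset H_\bn\times S_\ba$ parametrizes the chains $\cE_{r+1}\subset\cE_r\subset\dots\subset\cE_1$. By \cite{GSY} it has a perfect obstruction theory with virtual tangent bundle
\begin{equation}\label{eq:tangent}
R\pi_*\sum_{i=1}^r\big(\bar\cE_{i+1}\cE_i-\bar\cE_i\cE_i\big).
\end{equation}
By \cite[Theorem 5.6]{GT} the push-forward of its virtual class to $H_\bn\times S_\ba$ is
\begin{equation}\label{eq:GT}
\mathsf C_\bn\cap\big([H_\bn]\times[S_\ba]^{vir}\big),\qquad
\mathsf C_\bn=\prod_{i=1}^r c_{n_i+n_{i+1}}\big(R\pi_*(\cO(\cD_i)-\bar\cE_{i+1}\cE_i)\big).
\end{equation}

Define classes in equivariant $K$-theory by
\begin{equation}\label{eq:T}
\FF_\bn=\sum_{i=1}^r\sL^{1-i}(1-\bar\cE_i),\qquad
\sT_\bn=\FF_\bn-\sL\,\bar\FF_\bn-(1-\sL)\,\FF_\bn\bar\FF_\bn .
\end{equation}
For $\bn=0$ these are integral combinations of line bundles on $S\times S_\ba$. Let
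\[
\chi_\ba=\rk R\pi_*\FF_0,\qquad \eta_k=\cD_k|_{pt\times S_\ba},\qquad \eta=\sum_k k\,\eta_k .
\]
For a class $V=\sum_wV_w\ft^w$ put
\[
\mathsf c(V)=\prod_{w\neq0}\sum_{j\geq0}c_j(V_w)\,w^{-j},\qquad
\mathsf e(V)=\mathsf c(V)\prod_{w\neq0}w^{\rk V_w}.
\]
Thus $\mathsf e(V)$ is the Euler class of the moving part of $V$ at $u=1$. Finally put
\begin{equation}\label{eq:Z}
\sZ=\sum_\bn(-q)^{|\bn|}\int_{H_\bn}
\frac{\mathsf C_\bn}{\mathsf e\big(R\pi_*(\sT_\bn-\sT_0)\big)}\ \in H^*(S_\ba)[[q]].
\end{equation}

\begin{proposition}\label{prop:nested}
If $r$ is at least the degree of $\beta$ with respect to an ample divisor, then
\[
Z^{PT}_{\beta,\ell}=\sum_{\sum k\alpha_k=\beta}(-q)^{\chi_\ba}
\int_{[S_\ba]^{vir}}\frac{\eta^\ell\,\sZ}{\mathsf e(R\pi_*\sT_0)} .
\]
\end{proposition}

\begin{proof}
Consider a family of $\C^*$-fixed pairs $\cO_X\to G$ over a scheme. Since $p_*\cO_X=\bigoplus_{i\geq0}\sL^{-i}$, the weight decomposition has the form $p_*G=\bigoplus_{i=1}^rG_i\otimes\sL^{1-i}$. The family is therefore equivalent to families of stable pairs $s_i:\cO_S\to G_i$, possibly zero, together with maps $G_i\to G_{i+1}$ taking $s_i$ to $s_{i+1}$.

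We dualize, as in \cite[Appendix B]{PT3}. A flat family $G_i$ of pure one-dimensional sheaves on $S$ has a locally free resolution of length one. So $G_i^D=\mathcal{E}xt^1(G_i,\cO)$ is again such a family, and
\[
G_i^{DD}=G_i,\qquad \mathrm{Hom}(\cO,G_i)=\mathrm{Ext}^1(G_i^D,\cO),\qquad \mathrm{Hom}(G_i^D,\cO)=0 .
\]
Thus $s_i$ is equivalent to an extension $0\to\cO\to\cE_i\to G_i^D\to0$, and the derived dual of $\cE_i$ is the complex $\cO\to G_i$. On a fiber, $\mathcal{E}xt^1(\cE_i,\cO)$ is the cokernel of $s_i$. Hence the pair is stable exactly when $\cE_i$ is torsion free. Conversely, the quotient of a torsion free sheaf of rank one by a nonzero section is pure of dimension one or zero. Maps $G_i\to G_{i+1}$ preserving the sections correspond bijectively to maps $\cE_{i+1}\to\cE_i$ which are the identity on $\cO$.

A flat family of torsion free sheaves of rank one is a family of ideals of points tensored by its determinant. The induced maps of determinants define the divisors $\cD_i$. This identifies the fixed scheme with a disjoint union of schemes $S_\ba^{[\bn]}$. In $K$-theory $G_i=1-\bar\cE_i$, so $G$ is the push-forward of $\FF_\bn$ by the zero section. It follows that
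\[
\beta=\sum k\alpha_k,\qquad \chi(G)=\chi_\ba+|\bn|,\qquad \theta=\eta .
\]

The virtual tangent bundle of $P_n(X,\beta)$ is $\chi(\cO_X,G)+\chi(G,\cO_X)-\chi(G,G)$. By the Koszul resolution of the zero section it equals $R\pi_*\sT_\bn$. With $\cE=\sum_{i=1}^r\sL^{i-1}\cE_i$, expanding \eqref{eq:T} gives
\[
\sT_\bn=\sL^{1-r}\cE-\sL^r\bar\cE-(1-\sL)\,\cE\bar\cE .
\]
So the weight zero part of $R\pi_*\sT_\bn$ is \eqref{eq:tangent}. On a projective scheme the virtual class depends only on the $K$-theory class of the virtual tangent bundle \cite{Si}. The two virtual classes on $S_\ba^{[\bn]}$ therefore agree, and \eqref{eq:GT} finishes the proof.
\end{proof}

\section{Universal polynomials}\label{sec:universal}
\subsection{}
A prime will denote the derivation $q\,d/dq$. Let $\Lambda_n$ be the degree $n$ part of $\Q[p_1,p_2,\dots]$, where $\deg p_k=k$. Its monomials are indexed by the partitions $\mu=(1^{m_1}2^{m_2}\cdots)$ of $n$. With $\partial_k=\partial/\partial p_k$ and $\omega_k=\frac{k^2}{2}\frac{1+q^k}{1-q^k}$, consider the operator
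\[
M=(1+t)\sum_{k\geq1}\omega_k\,p_k\partial_k
+\frac12\sum_{k,l\geq1}\big(kl\,p_{k+l}\partial_k\partial_l-t(k+l)\,p_kp_l\partial_{k+l}\big)
\]
on $\Lambda_n\otimes\Q(q,t)$. In the notation of \cite{OP3} it is $-\mathsf M(-q,t,1)$.

At $t=0$ the matrix $M$ is triangular with diagonal entries $\sum m_k\omega_k$. These are distinct, because the $\omega_k$ are linearly independent. So for each $\mu$ there is a unique eigenvalue
\[
E_\mu=\sum_k m_k\omega_k+O(t)\ \in\Q(q)[[t]].
\]
Let $\varepsilon$ be the linear form taking the coefficient of $p_1^n$. Define $\rho_\mu\in\Q(q)((t))$ by
\[
\varepsilon\big((z-M)^{-1}p_1^n\big)=\sum_{|\mu|=n}\frac{\rho_\mu}{z-E_\mu},
\]
and put $E^0_\mu=\sum_i\sum_{j=1}^{\mu_i}\big(j-\frac12+(i-\frac12)t\big)$.

The operator $M$ is self-adjoint for the form in which the monomials are orthogonal with norms $\prod_k m_k!\,(-k/t)^{m_k}$. Up to sign and a scalar summand, it is a multiplication operator in the quantum cohomology of $(\C^2)^{[n]}$, whose unit is $p_1^n/n!$ \cite{OP1}. Since its spectrum is simple, $p_1^n$ is a cyclic vector. By self-adjointness the forms $\varepsilon M^j$ span the dual space. In particular there are eigenvectors $\psi_\mu$ with $\varepsilon(\psi_\mu)=1$, and
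\begin{equation}\label{eq:rho}
\rho_\mu=\langle p_1^n,p_1^n\rangle/\langle\psi_\mu,\psi_\mu\rangle\neq0 .
\end{equation}

\begin{proposition}\label{prop:universal}
There are unique homogeneous polynomials $\ff_j,\fg_j$ of degree $j\geq1$ in $h_1,\dots,h_r,t$, with coefficients in $q\Q[[q]]$, such that $\ff=\sum\ff_j$ and $\fg=\sum\fg_j$ satisfy
\begin{equation}\label{eq:fg}
\ff'(t\mm,t)=t\,(E_\mu^0-E_\mu),\qquad
\Big(\frac{\partial\ff}{\partial t}+t\,\fg\Big)'(t\mm,t)=\frac t2\,\frac{\rho_\mu'}{\rho_\mu}
\end{equation}
for all $\mm\in\mathbb Z_{\geq0}^r$ and $\mu=(1^{m_1}\cdots r^{m_r})$. For every $S$, $L$ and $\ba$,
\begin{equation}\label{eq:logZ}
\log\sZ=\pi_*\sum_{j\geq1}\Big((1+L)^{2-j}\,\ff_j(\cD,-K)+c_2(S)\,\fg_j(\cD,0)\Big),
\end{equation}
where $\cD=(\cD_1,\dots,\cD_r)$.
\end{proposition}

Equations \eqref{eq:fg} give the values $\ff_j(\mm,1)$, and then the values $\fg_j(\mm,1)$. A polynomial of degree at most $j$ is recovered by interpolation from its values at the points with $\sum m_k\leq j$. This proves uniqueness and is a finite procedure for computing each polynomial. It also shows that setting $h_r=0$ gives the polynomials for $r-1$.

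For the rest of the proof we use \eqref{eq:Z} in a second situation, which we call the \emph{affine case}. Here $S$ is a finite disjoint union of planes, each with its own torus action. The space $S_\ba$ is replaced by a point, and $\cO(\cD_k)$ and $L$ are arbitrary equivariant line bundles. The classes $\sT_\bn-\sT_0$ and $\cO(\cD_i)-\bar\cE_{i+1}\cE_i$ are supported on the universal finite subschemes. So $\sZ$ makes sense, all integrals being defined by localization.

\begin{lemma}\label{lem:EGL}
There is a series $\cF\in q\,\Q[[q,h_1,\dots,h_r,c_1,c_2,y]]$ such that
\[
\log\sZ=\pi_*\cF\big(\cD,c_1(S),c_2(S),L\big)
\]
in both the projective and the affine case. Moreover
\begin{equation}\label{eq:homog}
\cF(h,c_1,c_2,y)=\nu^2\,\cF(h/\nu,\,c_1/\nu,\,c_2/\nu^2,\,0),\qquad \nu=1+y .
\end{equation}
\end{lemma}

\begin{proof}
The ranks of the weight spaces of $R\pi_*(\sT_\bn-\sT_0)$ depend only on $\bn$. By Grothendieck--Riemann--Roch, each homogeneous part of the integral in \eqref{eq:Z} is therefore a universal linear combination of integrals over spaces $H_\bn\times S^m$. The integrands are polynomials in pull-backs of $\ch(\cI_i)$, $\cD_k$, $c_1(S)$, $c_2(S)$ and $L$. Allow also the Chern characters of the diagonals of $S^m$. The recursion of \cite[Proposition 3.1]{EGL}, applied to one factor of $H_\bn$, rewrites such an integral by a universal rule as another one, with $n_i$ lowered and $m$ raised by one. The remaining factors and $S_\ba$ only play the role of parameters. The recursion uses the two proper equivariant maps from $S^{[n-1,n]}$ to $S^{[n]}$ and to $S^{[n-1]}\times S$, so it is the same in the affine case.

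When $\bn=0$ is reached, the diagonals can be integrated out. We conclude that each homogeneous part of each coefficient of $\log\sZ$ is a universal polynomial $U$ in finitely many classes $\pi_*P$. Here $P$ runs over monomials in $\cD_k,c_1(S),c_2(S),L$.

Now take one plane with tangent weights $\epsilon_1,\epsilon_2$, and let $\cO(\cD_k)$ and $L$ have weights $h_k$ and $y$. At an $r$-tuple of monomial ideals, the tangent space of $H_\bn$ is $\sum\chi(1-\bar\cE_i\cE_i)$. Also $\chi(\cO(\cD_i)-\bar\cE_{i+1}\cE_i)$ is a genuine representation of dimension $n_i+n_{i+1}$ \cite{CO}, so $\mathsf C_\bn$ restricts to an Euler class. By \eqref{eq:tangent} we get
\begin{equation}\label{eq:plane}
\sZ=\sum_{I_1,\dots,I_r}\frac{(-q)^{|\bn|}}{e\big(\chi(\sT_\bn-\sT_0)\big)},
\end{equation}
where $e$ is the product of all the weights, and $\sL$ has weight $\nu$. For a union of planes, the same calculation gives the product of the series \eqref{eq:plane}.

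Thus $U(v_1+\dots+v_m)=\sum U(v_i)$ whenever each $v_i$ is a generic value of the vector $(P/\epsilon_1\epsilon_2)_P$. The functions $P/\epsilon_1\epsilon_2$ are linearly independent, so such vectors contain a basis. The polynomial $U$ agrees with a linear form on all positive integral combinations of this basis, and is therefore linear. These linear forms define $\cF$. Finally, $\chi(\sT_\bn-\sT_0)$ has rank zero, so each term of \eqref{eq:plane} is homogeneous of degree zero in $h,\epsilon_1,\epsilon_2,\nu$. Since $\cF=\epsilon_1\epsilon_2\log\sZ$, this gives \eqref{eq:homog}.
\end{proof}

We also need the known evaluation of the one-leg vertex. Let $\C^3$ have coordinates $x_1,x_2,x_3$ and tangent weights $t,s,1$. Let $C_\mu$ be the monomial thickening of the $x_2$-axis whose cross section has rows of lengths $\mu_i$ in the $x_3$-direction. Let $V_\mu=1+O(q)$ be the equivariant stable pairs vertex \cite{PT2} of $C_\mu$, with $-q$ as box counting variable. Then
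\begin{equation}\label{eq:vertex}
V_\mu=\varepsilon(\Psi),\quad\text{where }\ \Psi\in\Lambda_n\otimes\Q(t,s)[[q]]\ \text{ satisfies }\ E_\mu^0\Psi-s\Psi'=M\Psi .
\end{equation}
This is due to \cite[\S11]{OP2} for ideal sheaves, and the two normalized vertices agree by \cite{KLT}; see also \cite{PP}.%
\footnote{$\Psi$ is the solution whose constant term is the Jack polynomial of $\mu$. In \cite{OP2} the vertex is extracted from the localization formula for the cap $\cO(-1)\oplus\cO$. The form \eqref{eq:vertex} results from using instead the cap $\C^2\times\PP^1$, whose series is the unit class (it has degree zero, so it does not depend on $s$), together with the unitarity of the fundamental solution \cite{OP3}. For example $V_{(1)}=(1-q)^{(1+t)/s}$.}

\begin{proof}[Proof of Proposition \ref{prop:universal}]
Define $\ff$ and $\fg$ by
\[
\cF(h,c_1,c_2,0)\equiv\ff(h,c_1)+c_2\,\fg(h,c_1)\pmod{c_2^2}.
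\]
In \eqref{eq:plane} put $(\epsilon_1,\epsilon_2)=(t,s)$, $y=0$ and $h=t\mm$. This means that $\cD_k$ is the divisor $x_1^{m_k}=0$. No denominator vanishes, because the factors involving $h$ in a denominator have nonzero constant term.

Suppose that $\cE_{i+1}\not\subset\cE_i$ for some $i$. Then $\mathrm{Hom}(\cE_{i+1},\cE_i)$ has no invariant vector, whereas $H^0(\cO(\cD_i))$ has one. Also $\mathrm{Ext}^2(\cE_{i+1},\cE_i)=0$ on the plane. So $\chi(\cO(\cD_i)-\bar\cE_{i+1}\cE_i)$ contains the zero weight, and the term vanishes. By the duality in the proof of Proposition \ref{prop:nested}, the remaining terms correspond to the torus fixed stable pairs on $\C^3$ with support curve $C_\mu$. For these, $\chi(\sT_\bn-\sT_0)$ is the vertex character. Hence the sum is $V_\mu$.

Taking $\mm=0$ shows that $\cF$ vanishes at $h=0$. In particular $\ff$ and $\fg$ have no constant terms, and \eqref{eq:logZ} follows from Lemma \ref{lem:EGL}. For general $\mm$ we have $ts\log V_\mu=\cF(t\mm,t+s,ts,0)$. Thus
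\[
s\log V_\mu=U_0+sU_1+O(s^2),
\]
where
\[
U_0=\frac1t\,\ff(t\mm,t),\qquad U_1=\frac1t\Big(\frac{\partial\ff}{\partial t}+t\,\fg\Big)(t\mm,t).
\]

We claim that $\phi=\Psi/V_\mu$ has a power series expansion in $s$. The series $ts\log V_\mu$ lies in the ring $\Q[t,s]_{(t,s)}[[q]]$. Its fraction field embeds both in $\Q(t,s)((q))$ and in $\mathbb L((s))$, where $\mathbb L=\Q((q))((t))$. Let $\nabla=E^0_\mu-s\,q\,d/dq$. By \eqref{eq:vertex}, $\nabla^jV_\mu=\varepsilon_j(\Psi)$ for linear forms $\varepsilon_j\equiv\varepsilon M^j \pmod s$ with coefficients in $\Q(q)[t,s]$. The quotients $\varepsilon_j(\phi)=\nabla^jV_\mu/V_\mu$ are differential polynomials in $s(\log V_\mu)'$. So they lie in that fraction field, with images in $\mathbb L[[s]]$. As the $\varepsilon M^j$ span the dual space, the same is true of the coordinates of $\phi$.

Write $\phi=\phi_0+s\phi_1+\cdots$, so that $\varepsilon(\phi_0)=1$. The first two orders of \eqref{eq:vertex} are
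\begin{equation}\label{eq:WKB}
M\phi_0=E\phi_0,\qquad (M-E)\phi_1=-U_1'\phi_0-\phi_0',\qquad\text{where } E=E_\mu^0-U_0' .
\end{equation}
So $E=E_\kappa$ for some partition $\kappa$ of $n$. If $\mu=(k)$, setting $t=0$ and then $q=0$ gives $\sum\kappa_i^2=k^2$, whence $\kappa=(k)$. In general
\[
E|_{t=0}=\tfrac12\sum_k k^2m_k-\ff_1'(\mm,1)
\]
is linear in $\mm$, because $\ff$ vanishes at $h=0$. It therefore equals $\sum m_k\omega_k$, and $\kappa=\mu$. This is the first equation of \eqref{eq:fg}, and it shows that $\phi_0=\psi_\mu$. Pairing the second equation of \eqref{eq:WKB} with $\psi_\mu$ gives
\[
U_1'=-\tfrac12\,\langle\psi_\mu,\psi_\mu\rangle'/\langle\psi_\mu,\psi_\mu\rangle .
\]
By \eqref{eq:rho} this is the second equation of \eqref{eq:fg}.
\end{proof}

\subsection{}
For $a,b\geq1$ put
\[
P_{a,b}=a-(a+b)q^b+b\,q^{a+b},\qquad \Gamma_{a,b}=\frac{P_{a,b}P_{b,a}}{ab}.
\]
The next two lemmas are proved in Appendices \ref{app:low} and \ref{app:rational}.

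\begin{lemma}\label{lem:low}
We have $\ff_1=\sum_k k\,h_k\log(1-q^k)$ and
\begin{align*}
\ff_2=t\,\ff_1&+\sum_{k<l}h_kh_l\log\frac{\Gamma_{k,l}}{\Gamma_{k,l-k}}
+\sum_k h_k(h_k-t)\log(1-q^k)\\
&-t\sum_kh_k\sum_{j=1}^{k-1}\log\frac{P_{j,k-j}}{j}.
\end{align*}
\end{lemma}

\begin{lemma}\label{lem:rational}
The coefficients of $\ff_j$ for $j\geq3$, and of $\fg_j$ for $j\geq1$, are rational functions of $q$.
\end{lemma}

\section{Formula for the generating function}\label{sec:formula}
Let $q=e^{\sqrt{-1}\lambda}$. Put
\[
\bb[k]=\Big(2\sin\frac{k\lambda}2\Big)^2=-q^{-k}(1-q^k)^2,\qquad
R_{a,b}=a+b-aq^{-b}-bq^a=-q^{-b}P_{a,b},
\]
\[
A_k=\bb[k]\prod_{j=1}^{k-1}\frac{R_{j,k-j}}{k},\qquad
B_{k,l}=\frac{R_{k,l}\,R_{l,k}}{R_{k,l-k}\,R_{l-k,k}}\quad(k<l).
\]
Let $\ba=(\alpha_1,\alpha_2,\dots)$ be a sequence of effective classes, almost all zero. Define
\[
W_\ba=\prod_kA_k^{\alpha_k.K}\,\big(k\,\bb[k]\big)^{d(\alpha_k)}\prod_{k<l}B_{k,l}^{\alpha_k.\alpha_l}
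\]
and, with $\sT_0$ as in \eqref{eq:T},
\[
\Theta_\ba=\frac1{\mathsf c(R\pi_*\sT_0)}\,
\exp\pi_*\bigg(\sum_{j\geq3}\frac{\ff_j(\cD,-K)}{(1+L)^{j-2}}+c_2(S)\sum_{j\geq1}\fg_j(\cD,0)\bigg).
\]
This class does not depend on the choice of a large $r$, and its part of degree zero is $1$. By Lemma \ref{lem:rational} it lies in $H^*(S_\ba)\otimes\Q(q)$, so it can be expanded in $\lambda$.

\begin{theorem}\label{thm:formula}
For every smooth projective surface $S$ and every line bundle $L$,
\[
\exp(F_{S,L})=\sum_\ba\ \prod_{k\geq1}\Bigg[Q^{k\alpha_k}
\bigg(\frac{\sin(k\lambda/2)}{k\lambda/2}\bigg)^{k\,\alpha_k.(L-K)}\Bigg]\,
W_\ba\int_{[S_\ba]^{vir}}e^{x\eta}\,\Theta_\ba .
\]
\end{theorem}

Only finitely many $\ba$ contribute to a given $Q^\beta$. With $d=\sum d(\alpha_k)$, the term of $\ba$ involves only the $\ff_j$ with $j\leq d+2$ and the $\fg_j$ with $j\leq d$.

\begin{proof}
We first compute $Z^{PT}_{\beta,\ell}$. Write $R\pi_*\sT_0=\sum V_w\ft^w$. By Propositions \ref{prop:nested} and \ref{prop:universal}, the contribution of $\ba$ is $Y_1Y_2\int_{[S_\ba]^{vir}}\eta^\ell\,\Theta_\ba$, with scalars
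\[
Y_1=(-q)^{\chi_\ba}\prod_{w\neq0}w^{-\rk V_w},\qquad
Y_2=\exp\pi_*\big((1+L)\ff_1(\cD,-K)+\ff_2(\cD,-K)\big).
\]
Put $\delta=L-K$, $\beta_i=\sum_{k\geq i}\alpha_k$ and $\chi_i=-\frac12\beta_i^2+(\frac12-i)\beta_i.K$. Riemann--Roch applied to \eqref{eq:T} gives
\[
\chi_\ba=-\sum_{k<l}k\,\alpha_k.\alpha_l-\sum_k\Big(k\,d(\alpha_k)+\tbinom{k+1}2\alpha_k.K+\tbinom k2\alpha_k.\delta\Big)
\]
and
\begin{align*}
\sum_w(\rk V_w)\,\ft^w={}&\sum_i\chi_i\,(\ft^{1-i}-\ft^i)+\sum_i(\beta_i.\delta)\big((1-i)\ft^{1-i}+i\,\ft^i\big)\\
&+(1-\ft)\sum_{i,j}(\beta_i.\beta_j)\,\ft^{i-j}.
\end{align*}
Substitute $\alpha_k^2=2d(\alpha_k)+\alpha_k.K$ and sum the geometric series. The last expression becomes
\begin{align*}
&\sum_{k<l}\alpha_k.\alpha_l\sum_{i=1}^k(\ft^{i-l}-\ft^{l+1-i})
+\sum_k\sum_{i=1}^k\big(d(\alpha_k)+(1-i)\,\alpha_k.K\big)(\ft^{1-i}-\ft^i)\\
&\qquad+\sum_k\alpha_k.\delta\sum_{i=1}^k\big((1-i)\ft^{1-i}+i\,\ft^i\big).
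\end{align*}
This determines $Y_1$, and Lemma \ref{lem:low} determines $Y_2$. Each is a product of powers, with the following exponents and bases:
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{|c|c|c|}\hline
\text{exponent}&\text{base in }Y_1&\text{base in }Y_2\\\hline
\alpha_k.\alpha_l\ (k<l)&q^{-k}\,l/(l-k)&\Gamma_{k,l}/\Gamma_{k,l-k}\\
d(\alpha_k)&-k\,q^{-k}&(1-q^k)^2\\
\alpha_k.K&(-1)^kq^{-k(k+1)/2}\,(k-1)!\,k^{1-k}&(1-q^k)^2\prod_{j=1}^{k-1}(P_{j,k-j}/j)\\
\alpha_k.\delta&q^{-k(k-1)/2}\,k^{-k}&(1-q^k)^k\\\hline
\end{array}
\]
The products of the two bases in the four rows are
\[
B_{k,l},\qquad k\,\bb[k],\qquad A_k,\qquad
\Big(-\sqrt{-1}\,\lambda\,q^{1/2}\cdot\frac{\sin(k\lambda/2)}{k\lambda/2}\Big)^k .
\]
Since $\sum k\,\alpha_k.\delta=(L-K).\beta$, Proposition \ref{prop:GWPT} proves the theorem when $L-K$ is nef.

For general $L$, choose an ample bundle $H$ and replace $L$ by $L\otimes H^a$. Compare the coefficients of a monomial $\lambda^jQ^\beta x^\ell$ on the two sides. On the left it is a polynomial in $a$, by Grothendieck--Riemann--Roch for the universal curve. On the right there are finitely many terms. The factor $W_\ba$ does not depend on $a$, and $\Theta_\ba$ is polynomial in $a$. The remaining factors are series $1+O(\lambda^2)$ raised to powers linear in $a$, so their coefficients are polynomials in $a$ as well. The two polynomials agree for $a\gg0$, hence also for $a=0$.
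\end{proof}

The proof also shows that \eqref{eq:GWPT} holds for every $L$. In two large classes of surfaces the integral in the theorem is elementary.

\begin{corollary}\label{cor:cases}
\begin{enumerate}
\item[(a)] Suppose $H^1(\cO_S)=H^2(\cO_S)=0$. Then $\cD_k=\alpha_k+\eta_k$, and the integral in Theorem \ref{thm:formula} is the coefficient of $\prod_k\eta_k^{d(\alpha_k)}$ in the power series $e^{x\eta}\Theta_\ba$.
\item[(b)] Suppose $H^2(\cO_S)\neq0$. Then the integral is $\prod_kSW(\alpha_k)$, where $SW(\alpha)$ is the degree of $[S_\alpha]^{vir}$.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (a), $S_\alpha$ is the linear system $|\alpha|$. When it is nonempty, $H^2(\cO(\alpha))=0$ and the obstruction bundle is $H^1(\cO(\alpha))\otimes\cO(1)$. So the virtual class is that of a linear subspace of dimension $d(\alpha)$. In case (b), the Seiberg--Witten invariants vanish unless $d(\alpha)=0$ \cite{DKO}. Only the constant term of $e^{x\eta}\Theta_\ba$ then contributes.
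\end{proof}

\section{Examples}\label{sec:examples}
Put $z=1/\bb[1]$, $h_1=h$ and $h_k=0$ for $k\geq2$. The partitions $(1^m)$ with $m\leq4$ give
\[
\fg_1=zh,\qquad \fg_2=zh(h-t)-\tfrac12z^2h(7h-6t),
\]
\[
\ff_3=h(h-t)\,\fg_1,\qquad \ff_4=h(h-t)\,\fg_2 .
\]
Take $L=K$ and $x=0$ in Corollary \ref{cor:cases}(a). With $d=d(\alpha)$, the term of $\ba=(\alpha,0,\dots)$ is the coefficient of $\eta^d$ in
\[
\bb[1]^{\,\alpha.K+d}\,(1-\eta)^{d+1}\exp\Big(a_1z\,\eta+\big(a_2z-\tfrac12a_3z^2\big)\eta^2+O(\eta^3)\Big),
\]
where
\begin{gather*}
a_1=3\alpha^2+2\alpha.K+c_2,\qquad a_2=6\alpha^2+3\alpha.K+c_2,\\
a_3=42\alpha^2+39\alpha.K+6K^2+7c_2 .
\end{gather*}
The expressions $a_1$ and $\frac12(a_1^2-a_3)$ are the classical numbers of curves with one and two nodes \cite{KP}.

\begin{remark}
\begin{enumerate}
\item[(a)] On a cubic surface, with the usual basis $l,e_1,\dots,e_6$, the coefficients of $Q^{l-e_1}$ and $Q^l$ in $\exp(F_{S,K})$ are $-2z+5z^2$ and $3z-12z^2+15z^3$. Removing the disconnected contributions leaves $-2z$ and $3z$. This agrees with the Gopakumar--Vafa invariants in \cite[Table 1]{KM}.
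\item[(b)] Let $S$ be simply connected with $K$ ample, $K^2=1$ and $p_g=0$. Then $c_2=11$ and $d(2K)=1$. By the Hodge index theorem no effective class has $K.\alpha=1$ and $d(\alpha)\geq0$. Therefore
\[
\sum_{g}N_{g,2K,0}(K)\,\lambda^{2g-2}=27\,\bb[1]^2-2\,\bb[1]^3 .
\]
\item[(c)] For a $(-1)$-curve $e$ and $L=K$, the coefficients of $Q^e,Q^{2e},Q^{3e}$ in $\exp(F_{S,K})$ are
\[
A_1^{-1},\qquad A_2^{-1},\qquad A_3^{-1}+(A_1A_2B_{1,2})^{-1}.
\]
They are those of the conifold series $\prod_{n\geq1}(1-q^nQ^e)^n$. The last two terms have poles at $q=-2$ and $q=-\frac12$, which cancel in the sum.
\end{enumerate}
\end{remark}

\appendix
\section{The polynomials $\ff_1$ and $\ff_2$}\label{app:low}
\begin{proof}[Proof of Lemma \ref{lem:low}]
Rescale all the $p_k$ by a common square root of $t$, so that both off-diagonal parts of $M$ have order $t^{1/2}$. Second order perturbation theory then gives $E_\mu$ modulo $t^2$. Put
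\[
\gamma_{a,b}=\frac{ab(a+b)}{\omega_{a+b}-\omega_a-\omega_b}.
\]
One either joins two parts $a,b$ and cuts them again, or cuts a part $a+b$ and joins it again. For $a<b$ these two processes contribute
\[
t\,\gamma_{a,b}\big(m_am_b(m_{a+b}+1)-(m_a+1)(m_b+1)m_{a+b}\big),
\]
and for $a=b$ they contribute
\[
\tfrac t4\,\gamma_{a,a}\big(m_a(m_a-1)(m_{2a}+1)-(m_a+1)(m_a+2)m_{2a}\big).
\]
Adding up, we find modulo $t^2$
\begin{equation}\label{eq:pert}
\begin{split}
E_\mu\equiv{}&(1+t)\sum_km_k\omega_k+t\sum_{k<l}(\gamma_{k,l}-\gamma_{k,l-k})\,m_km_l\\
&+\frac t4\sum_k\gamma_{k,k}\,m_k(m_k-1)-\frac t2\sum_km_k\sum_{j=1}^{k-1}\gamma_{j,k-j}.
\end{split}
\end{equation}

To integrate this, put $v=a(1-q^b)$ and $w=b(1-q^a)$. Then
\[
P_{a,b}=v-q^bw,\quad P_{b,a}=w-q^av,\quad P_{a,b}'=-(a+b)q^bw,\quad P_{b,a}'=-(a+b)q^av .
\]
Direct expansion gives
\begin{gather*}
\omega_{a+b}-\omega_a-\omega_b=\frac{P_{a,b}P_{b,a}}{(1-q^a)(1-q^b)(1-q^{a+b})},\\
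q^bw\,P_{b,a}+q^av\,P_{a,b}=vw\,(1-q^{a+b})-P_{a,b}P_{b,a}.
\end{gather*}
Hence $\gamma_{a,b}=a+b-(\log\Gamma_{a,b})'$. Also $\omega_k=\frac{k^2}2-\big(k\log(1-q^k)\big)'$. Insert these in \eqref{eq:pert} and use \eqref{eq:fg}, recalling that $\ff$ vanishes at $q=0$. The lemma follows, since
\[
\Gamma_{k,k}=(1-q^k)^4,\qquad \prod_{j=1}^{k-1}\Gamma_{j,k-j}=\prod_{j=1}^{k-1}\Big(\frac{P_{j,k-j}}j\Big)^2 .\qedhere
\]
\end{proof}

\section{Rationality}\label{app:rational}
\begin{proof}[Proof of Lemma \ref{lem:rational}]
On $\Lambda_n$ consider the connection
\[
\nabla(t)=s\,q\frac d{dq}+M-n(1+t)\,\omega_1 .
\]
By \cite[Theorem 1]{OP3}, with $(t_1,t_2)=(t/s,1/s)$ and a rescaling of the $p_k$, there is an invertible matrix $\mathsf S$ over $\Q(q,t,s)$ such that
\[
\nabla(t)\,\mathsf S=\mathsf S\,\nabla(t-s).
\]
Let $\mathbb K=\Q(q)((t))$. The eigenvalues of $M$ are distinct elements of $\mathbb K$. So, order by order in $s$, one finds a gauge transformation over $\mathbb K[[s]]$ which makes $\nabla(t)$ diagonal, with entries
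\[
s\,q\frac d{dq}+a_\mu(t,s),\qquad a_\mu=E_\mu-n(1+t)\,\omega_1+O(s).
\]
The substitution $t\mapsto t-s$ is an automorphism of $\mathbb K[[s]]$, and it gives a diagonalization of $\nabla(t-s)$. In these two bases, the entries $\sigma_{\mu\kappa}\in\mathbb K((s))$ of $\mathsf S$ satisfy
\[
s\,\sigma_{\mu\kappa}'=\big(a_\kappa(t-s,s)-a_\mu(t,s)\big)\,\sigma_{\mu\kappa}.
\]
For $\mu\neq\kappa$ the lowest order in $s$ forces $\sigma_{\mu\kappa}=0$. Hence $\sigma_{\mu\mu}\neq0$, and its lowest coefficient $\sigma\in\mathbb K^*$ satisfies
\[
\sigma'/\sigma=n\,\omega_1-\partial E_\mu/\partial t .
\]
Write $\sigma=t^a\sigma_0\exp(\sum_{j\geq1}\sigma_jt^j)$ with $\sigma_j\in\Q(q)$. We see that for $j\geq2$ the coefficient of $t^j$ in $E_\mu$ is $-\sigma_{j-1}'/j$. As $E^0_\mu$ has degree one in $t$, the first equation of \eqref{eq:fg} shows that $\ff_j(\mm,1)\in\Q(q)$ for $j\geq3$ and all $\mm$. By interpolation, $\ff_j$ has rational coefficients.

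Now write $\rho_\mu\in\mathbb K^*$ in the same form as $\sigma$. The second equation of \eqref{eq:fg} shows that $(\partial\ff_{j+2}/\partial t+\fg_j)(\mm,1)\in\Q(q)$ for $j\geq1$. So $\fg_j$ has rational coefficients too.
\end{proof}

\begin{thebibliography}{KKLPV}

\bibitem[BFGW]{BFGW} P. Bousseau, H. Fan, S. Guo and L. Wu, \emph{Holomorphic anomaly equation for $(\PP^2,E)$ and the Nekrasov--Shatashvili limit of local $\PP^2$}, arXiv:2001.05347.

\bibitem[CO]{CO} E. Carlsson and A. Okounkov, \emph{Exts and vertex operators}, Duke Math. J. 161 (2012).

\bibitem[CK]{CK} H.-L. Chang and Y.-H. Kiem, \emph{Poincar\'e invariants are Seiberg--Witten invariants}, Geom. Topol. 17 (2013).

\bibitem[DF]{DF} D.-E. Diaconescu and B. Florea, \emph{The ruled vertex and nontoric del Pezzo surfaces}, arXiv:hep-th/0507240.

\bibitem[DKO]{DKO} M. D\"urr, A. Kabanov and Ch. Okonek, \emph{Poincar\'e invariants}, Topology 46 (2007).

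\bibitem[EGL]{EGL} G. Ellingsrud, L. G\"ottsche and M. Lehn, \emph{On the cobordism class of the Hilbert scheme of a surface}, J. Algebraic Geom. 10 (2001).

\bibitem[GSY]{GSY} A. Gholampour, A. Sheshmani and S.-T. Yau, \emph{Nested Hilbert schemes on surfaces: virtual fundamental class}, arXiv:1701.08899.

\bibitem[GT]{GT} A. Gholampour and R. P. Thomas, \emph{Degeneracy loci, virtual cycles and nested Hilbert schemes II}, Compos. Math. 156 (2020).

\bibitem[GNY]{GNY} L. G\"ottsche, H. Nakajima and K. Yoshioka, \emph{Instanton counting and Donaldson invariants}, J. Differential Geom. 80 (2008).

\bibitem[GP]{GP} T. Graber and R. Pandharipande, \emph{Localization of virtual classes}, Invent. Math. 135 (1999).

\bibitem[KKLPV]{KKLPV} J. Kim, S. Kim, K. Lee, J. Park and C. Vafa, \emph{Elliptic genus of E-strings}, arXiv:1411.2324.

\bibitem[KP]{KP} S. Kleiman and R. Piene, \emph{Enumerating singular curves on surfaces}, Contemp. Math. 241 (1999).

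\bibitem[KM]{KM} Y. Konishi and S. Minabe, \emph{Local Gromov--Witten invariants of cubic surfaces via nef toric degeneration}, arXiv preprint, July 2006.

\bibitem[KT]{KT} M. Kool and R. P. Thomas, \emph{Stable pairs with descendents on local surfaces I: the vertical component}, with an appendix by A. Pixton and D. Zagier, arXiv:1605.02576.

\bibitem[KLT]{KLT} N. Kuhn, H. Liu and F. Thimm, \emph{The 3-fold K-theoretic DT/PT vertex correspondence holds}, arXiv:2311.15697.

\bibitem[La]{La} T. Laarakker, \emph{Monopole contributions to refined Vafa--Witten invariants}, arXiv:1810.00385.

\bibitem[ObP]{ObP} G. Oberdieck and R. Pandharipande, \emph{The multiple cover formula for $K3$ and abelian surfaces}, arXiv:2605.30008.

\bibitem[OP1]{OP1} A. Okounkov and R. Pandharipande, \emph{Quantum cohomology of the Hilbert scheme of points in the plane}, Invent. Math. 179 (2010).

\bibitem[OP2]{OP2} A. Okounkov and R. Pandharipande, \emph{The local Donaldson--Thomas theory of curves}, Geom. Topol. 14 (2010).

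\bibitem[OP3]{OP3} A. Okounkov and R. Pandharipande, \emph{The quantum differential equation of the Hilbert scheme of points in the plane}, arXiv:0906.3587.

\bibitem[PP]{PP} R. Pandharipande and A. Pixton, \emph{Descendents on local curves: stationary theory}, arXiv:1109.1258.

\bibitem[PT1]{PT1} R. Pandharipande and R. P. Thomas, \emph{Curve counting via stable pairs in the derived category}, Invent. Math. 178 (2009).

\bibitem[PT2]{PT2} R. Pandharipande and R. P. Thomas, \emph{The 3-fold vertex via stable pairs}, Geom. Topol. 13 (2009).

\bibitem[PT3]{PT3} R. Pandharipande and R. P. Thomas, \emph{Stable pairs and BPS invariants}, J. Amer. Math. Soc. 23 (2010).

\bibitem[Pa]{Pardon} J. Pardon, \emph{Universally counting curves in Calabi--Yau threefolds}, arXiv:2308.02948.

\bibitem[Sc]{Sch} M. Schimpf, \emph{Stable pairs on local curves and Bethe roots}, arXiv:2409.09508.

\bibitem[Si]{Si} B. Siebert, \emph{Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in: Frobenius manifolds, Vieweg, 2004.

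\bibitem[Zh]{Zhou} J. Zhou, \emph{Localizations on moduli spaces and free field realizations of Feynman rules}, arXiv:math/0310283.

\end{thebibliography}
\end{document}
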